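\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{main}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{conj}{Conjecture}
\newenvironment{proof}{\medskip\noindent{\bf Proof.}}{\hfill\rule{.5em}{1em}\medskip}
\newenvironment{rmk}{\medskip\noindent{\bf Remark.}}{\hfill$\Box$\medskip}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\MinVol}{MinVol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\FF{{\mathbb F}}
\def\CP{{\mathbb C\mathbb P}}
\def\LL{{\mathfrak l}}

\begin{document}

\title{Einstein Metrics, Minimal Volumes,\\ and Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A lower bound on Ricci curvature can force a compact manifold to have large volume. We show that this happens, in every dimension $n\geq 4$, for manifolds with finite fundamental group. In particular, there are odd-dimensional manifolds with finite fundamental group and arbitrarily large minimal volume. In dimension four, we obtain a new homotopy obstruction to Einstein metrics, which applies even when the signature, simplicial volume, and minimal volume entropy all vanish.
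\end{abstract}

\section{Introduction}
\label{intro}

If $M$ is a smooth compact $n$-manifold, the number
$$
\Vol_r(M):=\inf\{\Vol(M,g)~|~r_g\geq -(n-1)g\}
$$
measures how far $M$ can be shrunk while its Ricci curvature $r$ is held above a fixed level. It is a lower bound for Gromov's {\em minimal volume} $\MinVol(M)$, where one instead requires the sectional curvatures to lie in $[-1,1]$. In dimension four, it also gives an obstruction \cite{gromov} to Einstein metrics, because any Einstein $4$-manifold satisfies
\begin{equation}
\label{euler}
\chi(M)\geq \frac{3}{4\pi^2}\Vol_r(M).
\end{equation}

Deciding which $4$-manifolds carry Einstein metrics is a central problem of the subject \cite{overview}, and is a principal reason for studying the larger class of Bach-flat metrics. For example, LeBrun's classification of Bach-flat K\"ahler surfaces \cite{lebbach} sorts the solutions according to the Einstein metrics they produce, and singles out a family whose topology forbids any Einstein metric at all. The obstruction used there is the Hitchin-Thorpe inequality $2\chi\geq 3|\tau|$, where $\tau$ is the signature \cite{hit}. As the supply of Einstein manifolds continues to grow \cite{ozuch}, one would like to know what other features of a homotopy type can play this role. The additional obstructions that have so far been extracted from \eqref{euler} detect the fundamental class in the rational homology of a large fundamental group.

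We will show that a {\em finite} group can also force the volume to be large. Unless otherwise stated, our manifolds are smooth, compact, connected, oriented, and without boundary.

\begin{main}
\label{finite}
For each $n\geq 4$ there is a constant $c_n>0$ with the following property. If the integer $k$ is sufficiently large, and if the prime $p$ is sufficiently large relative to $k$, there is a stably parallelizable $n$-manifold $M$, with fundamental group of order $p^{(2n+3)k}$, such that
$$
\MinVol(M)\geq \Vol_r(M)\geq c_nk^{n-1}.
$$
The same bound holds for every $n$-manifold that maps to $M$ with degree prime to $p$. If $n\geq 5$, one can moreover arrange that $\chi(M)=0$, so that all the characteristic numbers of $M$ vanish.
\end{main}

When combined with \eqref{euler}, this has the following consequence:

\begin{main}
\label{einstein}
Let $\chi$ and $\tau$ be any two integers of the same parity. Then there are infinitely many homotopy types of smooth $4$-manifolds $X$, with Euler characteristic $\chi$ and signature $\tau$, such that
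\begin{enumerate}
\item[{\rm (a)}] $X$ is not homotopy equivalent to any Einstein manifold;
\item[{\rm (b)}] some finite cover of $X$ is diffeomorphic to a connected sum of copies of $S^2\times S^2$, $S^1\times S^3$, $\CP_2$, and $\overline{\CP}_2$; and
\item[{\rm (c)}] the simplicial volume and minimal volume entropy of $X$ vanish.
\end{enumerate}
\end{main}

These statements should be compared with the following earlier results.

\begin{itemize}
\item Several lower bounds for $\Vol_r$ are already available.
\begin{itemize}
\item It dominates the simplicial volume \cite{gromov} and the minimal volume entropy \cite{bcg}, suitably normalized. Both vanish if $\pi_1$ is finite or nilpotent.
\item For aspherical manifolds, it controls the growth of homology in towers of covers \cite{sauer}.
\item In dimension four, Seiberg-Witten theory gives positive lower bounds even in the simply connected case \cite{lebric}. These depend on the smooth structure. By contrast, scalar curvature imposes no volume bound on a simply connected manifold of dimension $\geq 5$ \cite{petean}.
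\end{itemize}
We know of no earlier example, in any dimension $\geq 5$, with $\pi_1$ finite and $\Vol_r>0$.

\item The minimal volume also dominates the Euler and Pontryagin numbers, but this says nothing in odd dimensions. An old problem arising from \cite{gromov} asks whether a simply connected odd-dimensional manifold can have positive minimal volume. Theorem \ref{finite} answers the corresponding question for finite fundamental groups. It does not settle the simply connected case.

\item Sambusetti \cite{samb} used volume entropy to realize every pair $(\chi,\tau)$ of equal parity by manifolds with no Einstein metric; see also Kotschick \cite{kot}. Part (c) of Theorem \ref{einstein} puts our examples beyond the reach of these arguments.
\end{itemize}

The proof borrows ideas from two sources. Mapping a manifold to the nerve of a cover by small balls, and then applying a Margulis lemma, is Gromov's method \cite{gromov}; the Margulis lemma we need is due to Kapovitch and Wilking \cite{kw}. Finite $p$-groups with cohomology that cannot be seen by small subgroups were used by Bogomolov \cite{bog} and Peyre \cite{peyre} to study rationality problems, and our dimension count is in their spirit. The new step is to find finite groups in which the small subgroups are so rigid that the collapsed part of a manifold makes no contribution to certain cup products.

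We begin, in \S \ref{nerves}, with the necessary Riemannian geometry. In \S \ref{basic} we introduce the groups, and prove a volume inequality for any manifold whose fundamental group maps to one of them. Theorems \ref{finite} and \ref{einstein} are deduced in \S \ref{proofs}. Further consequences and open problems are collected in \S \ref{problems}.

\section{Ricci Curvature and Finite Covers}
\label{nerves}

Let us first recall why \eqref{euler} holds. For an Einstein metric with scalar curvature $s$ and Weyl tensor $W$, the $4$-dimensional Gauss-Bonnet formula reads
$$
8\pi^2\chi(M)=\int_M\left(|W|^2+\frac{s^2}{24}\right)d\mu .
$$
If $s\geq 0$, every constant multiple of $g$ has $r\geq 0$, so $\Vol_r(M)=0\leq\chi(M)$. If $s<0$, we rescale so that $r=-3g$, and obtain $8\pi^2\chi(M)\geq 6\Vol(M,g)$.

Our one deep geometric input is the following consequence of the generalized Margulis lemma \cite[Theorem 1]{kw}; see also the exposition in \cite{courtois}.

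\begin{lem}[Kapovitch-Wilking]
\label{margulis}
There are constants $\varepsilon=\varepsilon(n)\in(0,1)$ and $m=m(n)$ with the following property. If $(X^n,g)$ is compact, with $r\geq-(n-1)g$, then for every $x\in X$ the image of $\pi_1(B_\varepsilon(x))\to\pi_1(X)$ has a subgroup of index $\leq m$ which is nilpotent of class $\leq n$.
\end{lem}

A proper subgroup of a finite $p$-group has index at least $p$. For large $p$, the finite-index ambiguity therefore disappears in any $p$-group quotient. We combine this observation with the deformation technique of Federer and Fleming \cite{ff}. Throughout, $C$ denotes a constant that depends only on $n$, and may change from line to line.

\begin{lem}
\label{nerve}
Let $(X^n,g)$ satisfy $r\geq -(n-1)g$. Let $G$ be a finite $p$-group with $p>m(n)$, and let $\hat X\to X$ be the (possibly disconnected) principal $G$-cover associated with a homomorphism $\rho:\pi_1(X)\to G$. Then there is an equivariant continuous map from $\hat X$ to a finite simplicial $G$-complex $Y$ of dimension $\leq n$ such that
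\begin{enumerate}
\item[{\rm (i)}] the stabilizer $G_\sigma$ of each simplex $\sigma$ fixes $\sigma$ pointwise, and is nilpotent of class $\leq n$; and
\item[{\rm (ii)}] $Y$ has at most $C\Vol(X,g)$ orbits of $n$-simplices.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a maximal $\varepsilon/2$-separated set $\{x_i\}\subset X$, and set $U_i=B_\varepsilon(x_i)$. By the Bishop-Gromov inequality, no point lies in more than $C$ of these balls. The functions $f_i=\max(0,\varepsilon-d(x_i,\cdot))$ have sum at least $\varepsilon/2$, so the $\varphi_i=f_i/\sum_jf_j$ form a $C$-Lipschitz partition of unity.

Cover $\hat X$ by the connected components of the preimages of the $U_i$, each labeled by its index $i$, and let $N$ be the nerve of this cover. We make each simplex of $N$ a standard Euclidean simplex. Pulling back the $\varphi_i$ and restricting them to these components gives an equivariant, locally $C$-Lipschitz map $\Phi:\hat X\to N$. Moreover, $\dim N\leq C$.

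The vertices of a simplex have distinct indices, so any element of $G$ that preserves a simplex fixes it pointwise. The stabilizer of a vertex is conjugate to the image of some $\pi_1(U_i)$ in $G$. By Lemma \ref{margulis}, this image has a subgroup of class $\leq n$ and index $<p$, and so is itself of class $\leq n$. Thus (i) holds for $N$, and for all its invariant subcomplexes.

For any equivariant Lipschitz map $\Phi:\hat X\to N$, set
$$
\mathbf{M}(\Phi)=\frac{1}{|G|}\int_{\hat X}J\Phi~d\mu ,
$$
where $J\Phi$ is the $n$-dimensional Jacobian. Our initial map has $\mathbf{M}(\Phi)\leq C\Vol(X,g)$. Suppose that $\Phi$ takes values in the $d$-skeleton, where $d>n$, and let $\sigma$ be a $d$-simplex. For $y$ in the concentric simplex of half the size, radial projection from $y$ to $\partial\sigma$ stretches $n$-volume at $z$ by at most $C|z-y|^{-n}$. Since $d>n$, the average of this factor over $y$ is bounded independently of $z$. The image of $\Phi$ is compact and has measure zero in $\sigma$, so we can choose $y$ outside it so that projection multiplies $\int_{\Phi^{-1}({\rm int}\,\sigma)}J\Phi$ by at most $C$. Make such a choice for one simplex in each orbit, and transport it by $G$. The resulting equivariant Lipschitz map takes values in the $(d-1)$-skeleton. After at most $C$ repetitions, $\Phi$ takes values in the $n$-skeleton, and still satisfies $\mathbf{M}(\Phi)\leq C\Vol(X,g)$.

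If an $n$-simplex $\sigma$ is contained in the image of $\Phi$, each of its points has at least $|G_\sigma|$ preimages, because $G$ acts freely on $\hat X$. By the area formula, the orbit of $\sigma$ therefore contributes at least the volume of a standard $n$-simplex to $\mathbf{M}(\Phi)$. Hence there are at most $C\Vol(X,g)$ such orbits. Every other $n$-simplex has an interior point outside the image, and we project equivariantly away from these points. We can thus take $Y$ to be the union of the $(n-1)$-skeleton with the $n$-simplices that were completely covered.
\end{proof}

\section{The Basic Inequality}
\label{basic}

Fix integers $k\geq n\geq 4$, and set $K=(2n+4)k$. For any commutative ring $R$, let $\LL(R)$ be the Lie algebra with $R$-basis $e_k,e_{k+1},\ldots,e_{K-1}$ and brackets
\begin{equation}
\label{witt}
[e_i,e_j]=(j-i)\,e_{i+j},
\end{equation}
where $e_j:=0$ for $j\geq K$. This is a truncation of the familiar algebra of formal vector fields on the line \cite{fuks}, with $e_j=t^{j+1}\partial/\partial t$.

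Since this algebra is nilpotent, the Campbell-Hausdorff formula
$$
u\cdot v=u+v+\tfrac12[u,v]+\cdots
$$
makes $\LL(\QQ)$ into a group, with identity $0$. In this group,
\begin{equation}
\label{comm}
u\cdot v\cdot u^{-1}\cdot v^{-1}=[u,v]+\cdots,\qquad
v\cdot u\cdot v^{-1}-u=-[u,v]+\cdots,
\end{equation}
where each omitted term is a rational multiple of the result of applying $\ad u$ and $\ad v$ one or more times to $[u,v]$. Let $D$ be a positive integer that clears the denominators in all three formulas. We will say that a prime $p$ is {\em admissible} if $p>\max(D,K,m(n))$. For any such $p$, the same formulas make $\LL(\FF_p)$ into a group
$$
G=G_{n,k,p}
$$
of order $p^{(2n+3)k}$.

Define the {\em depth} $\delta(u)$ of $u\in\LL(\FF_p)$ to be the least $j$ for which the coefficient of $e_j$ in $u$ is non-zero, with $\delta(0)=K$. Since $p>K$, equation \eqref{witt} gives
\begin{equation}
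\label{depth}
\delta([u,v])\geq\min\big(K,\delta(u)+\delta(v)\big),\quad\mbox{with equality if }\delta(u)\neq\delta(v).
\end{equation}
Let $\LL_j$ be the subspace of elements of depth $\geq j$, and set
$$
V=\LL(\FF_p)/\LL_{2k}\cong\FF_p^k .
$$
All brackets lie in $\LL_{2k}$, so the projection $u\mapsto\bar u$ is a homomorphism from $G$ to the additive group $V$. We will call a subgroup $H\subset G$ {\em visible} if its image $\bar H\subset V$ is non-zero. The groups $G$ were chosen for the following property:

\begin{lem}
\label{line}
Let $H\subset G$ be a visible subgroup of nilpotency class $\leq n$. Then the image of $H$ in the vector space $\LL(\FF_p)/\LL_{4k}$ lies in a unique $1$-dimensional subspace $\ell(H)$. In particular, $\bar H$ is a line in $V$. Moreover,
\begin{enumerate}
\item[{\rm (i)}] $\ell(H')=\ell(H)$ for every visible subgroup $H'\subset H$; and
\item[{\rm (ii)}] if $v\in G$ satisfies $\ell(vHv^{-1})=\ell(H)$, then $\bar v\in\bar H$.
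\end{enumerate}
\end{lem}

\begin{proof}
Choose $u\in H$ of depth $i<2k$. Any $v\in G$ can be written as $v=cu+w$, where $c\in\FF_p$ and the coefficient of $e_i$ in $w$ is zero. Then $j:=\delta(w)\neq i$, so $[u,v]=[u,w]$ has depth $\min(K,i+j)$. By \eqref{depth}, both expressions in \eqref{comm} have this same depth.

Suppose that $v\in H$. Set $v_0=v$ and $v_{a+1}=u\cdot v_a\cdot u^{-1}\cdot v_a^{-1}$. Repeating the previous observation shows that $\delta(v_a)=\min(K,ai+j)$ for all $a\geq1$. But $v_n=0$, because $H$ has class $\leq n$. Hence $j\geq K-ni>4k$, and $v\equiv cu$ modulo $\LL_{4k}$. This proves the existence of $\ell(H)$. Uniqueness and (i) follow, since the image of a visible subgroup is non-zero.

Now suppose that $v$ is as in (ii). Then $v\cdot u\cdot v^{-1}\equiv c'u$ modulo $\LL_{4k}$ for some $c'$, and projecting to $V$ shows that $c'=1$. Thus $i+j\geq 4k$, so $j>2k$ and $\bar v=c\bar u$.
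\end{proof}

We next define our invariant. Let $X$ be an $n$-manifold, and let $\rho:\pi_1(X)\to G$ be a homomorphism. Composition with $\pi_1(X)\to G\to V$ turns each $\alpha\in V^*$ into a class $\rho^*\alpha\in H^1(X,\FF_p)$. Since $p$ is odd, the form
$$
(\alpha_1,\ldots,\alpha_n)\longmapsto\langle\rho^*\alpha_1\cup\cdots\cup\rho^*\alpha_n,[X]\rangle
$$
is alternating. Identifying $v_1\wedge\cdots\wedge v_n$ with the form $\det[\alpha_i(v_j)]$, we may therefore regard it as an element
$$
\xi(X,\rho)\in\Lambda^nV .
$$
The {\em length} $|\xi|$ of an element $\xi\in\Lambda^nV$ is the least number of decomposable $n$-vectors with sum $\xi$. It is unchanged if $\xi$ is multiplied by a non-zero scalar.

\begin{lem}
\label{cup}
Give $X$ a triangulation which is a barycentric subdivision, and lift it to the $G$-cover $\hat X$. Let $\lambda$ be any $V$-valued function on the vertices of $\hat X$ which is equivariant, in the sense that $\lambda(uw)=\bar u+\lambda(w)$ for $u\in G$. Then
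\begin{equation}
\label{formula}
n!~\xi(X,\rho)=\sum_\Delta\big(\lambda(w_1)-\lambda(w_0)\big)\wedge\cdots\wedge\big(\lambda(w_n)-\lambda(w_0)\big),
\end{equation}
where $\Delta$ ranges over the $n$-simplices of $X$, and $(w_0,\ldots,w_n)$ is a positively ordered lift of $\Delta$.
\end{lem}

\begin{proof}
The class $\rho^*\alpha$ is represented by the cocycle whose value on an edge with lift $(w,w')$ is $\alpha(\lambda(w')-\lambda(w))$. Color each vertex by the dimension of the simplex of which it is the barycenter. Each of the $(n+1)!$ orderings of the colors then gives an Alexander-Whitney formula for the cup product. Adding these formulas, and writing $\lambda_j=\lambda(w_j)$, we obtain
$$
(n+1)!~\xi(\alpha_1,\ldots,\alpha_n)=\sum_\Delta\sum_{\pi}\sgn(\pi)\prod_{i=1}^n\alpha_i\big(\lambda_{\pi(i)}-\lambda_{\pi(i-1)}\big),
$$
where $\pi$ ranges over the permutations of $\{0,\ldots,n\}$. Now expand the product. Any monomial that omits two of the $\lambda_{\pi(j)}$ cancels in the sum over $\pi$. Exactly $n+1$ monomials remain, and the one that omits $\lambda_{\pi(j)}$ has sign $(-1)^j$. After summation over $\pi$, each yields the determinant of the matrix with columns $(1,\alpha_1(\lambda_j),\ldots,\alpha_n(\lambda_j))$, $0\leq j\leq n$, which equals $\det[\alpha_i(\lambda_j-\lambda_0)]$. Since $p>n+1$, we may divide by $n+1$.
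\end{proof}

The freedom to choose $\lambda$ now yields our key estimate.

\begin{prop}
\label{key}
There is a constant $C$, depending only on $n$, such that
$$
|\xi(X,\rho)|\leq C\Vol_r(X)
$$
for every $k\geq n$, every admissible $p$, every $n$-manifold $X$, and every homomorphism $\rho:\pi_1(X)\to G_{n,k,p}$.
\end{prop}

\begin{proof}
Let $g$ satisfy $r\geq-(n-1)g$, and let $\hat X\to Y$ be the map provided by Lemma \ref{nerve}. The simplices of $Y$ with visible stabilizer form a $G$-invariant subcomplex $Z\subset Y$. If $\sigma$ is a face of $\sigma'\subset Z$, then $G_{\sigma'}\subset G_\sigma$. By Lemma \ref{line}(i), the line $\ell(G_\sigma)$ is therefore constant on each connected component of $Z$.

Let $Y''$ be the second barycentric subdivision of $Y$; it still has at most $C\Vol(X,g)$ orbits of $n$-simplices. Write
$$
Y''=Y_-\cup Y_+,
$$
where $Y_-$ is the union of the closed simplices of $Y''$ that meet $Z$, and $Y_+$ is the union of those that do not. Then $Y_-$ is a regular neighborhood of $Z$, so each of its components $P$ contains exactly one component of $Z$. Thus $P$ determines a line $L_P=\bar G_\sigma\subset V$, where $\sigma$ is any simplex of $Z$ in $P$. If $v\in G$ preserves $P$, then
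$$
\ell(vG_\sigma v^{-1})=\ell(G_{v\sigma})=\ell(G_\sigma),
$$
and Lemma \ref{line}(ii) tells us that $\bar v\in L_P$. After choosing one component $P$ in each $G$-orbit, we can therefore unambiguously set
$$
A(vP)=\bar v+L_P .
$$
This equivariantly assigns an affine line in $V$ to every component of $Y_-$.

The stabilizer of any vertex of $Y_+$ has trivial image in $V$. Working one orbit at a time, we can thus choose an equivariant $V$-valued function $\lambda_+$ on the vertices of $Y_+$, subject to the condition that $\lambda_+(y)\in A(P)$ whenever $y$ also lies in a component $P$ of $Y_-$.

Next, triangulate $X$ by a sufficiently fine barycentric subdivision. Since $G$ acts freely on $\hat X$, the map $\hat X\to Y''$ has an equivariant simplicial approximation $\psi$: one makes the usual choice for one vertex in each orbit, and then translates. For a vertex $w$ of $\hat X$ with $\psi(w)\in Y_+$, set $\lambda(w)=\lambda_+(\psi(w))$. For the remaining vertices, choose $\lambda(w)\in A(P)$ equivariantly, where $P$ is the component containing $\psi(w)$.

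Now consider the terms of \eqref{formula}. If $\psi$ sends a simplex into $Y_-$, then the values of $\lambda$ at its vertices all lie on one affine line, so the corresponding term vanishes. Otherwise, $\psi$ sends the simplex into $Y_+$. If its image has dimension $<n$, two of the values of $\lambda$ coincide, and the term again vanishes. If its image is an $n$-simplex $(y_0,\ldots,y_n)$, the term is
$$
\pm\big(\lambda_+(y_1)-\lambda_+(y_0)\big)\wedge\cdots\wedge\big(\lambda_+(y_n)-\lambda_+(y_0)\big),
$$
which depends, up to sign, only on the $G$-orbit of the image. Collecting terms therefore expresses $\xi(X,\rho)$ as a sum of at most $C\Vol(X,g)$ decomposable $n$-vectors. Taking the infimum over $g$ proves the claim.
\end{proof}

\begin{rmk}
Although $\xi$ depends only on the homomorphism $\pi_1(X)\to V$, it is essential that this homomorphism lift to $G$. A flat torus has $\Vol_r=0$, yet realizes any decomposable $n$-vector.
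\end{rmk}

\section{The Proofs of Theorems \ref{finite} and \ref{einstein}}
\label{proofs}

It remains to show that the lifting condition leaves room for $\xi$ to be long. The reason is that the $\binom{k}{2}$ brackets of $e_k,\ldots,e_{2k-1}$ span a space of dimension less than $2k$. Set
$$
b=\binom{k}{n}-2k\binom{k}{n-2},
$$
and notice that $b\sim k^n/n!$ as $k\to\infty$.

\begin{prop}
\label{exist}
Suppose that $b>0$. For every sufficiently large prime $p$, there is a stably parallelizable $n$-manifold $M$ and an isomorphism $\rho:\pi_1(M)\to G_{n,k,p}$ such that
$$
|\xi(M,\rho)|\geq\frac{b}{nk}.
$$
\end{prop}

\begin{proof}
By our choice of $D$, the set $\Gamma=D\,\LL(\ZZ)$ is closed under the Campbell-Hausdorff product, and so is a lattice in the simply connected nilpotent Lie group $\LL(\RR)$. The compact nilmanifold $B=\Gamma\backslash\LL(\RR)$ is a $K(\Gamma,1)$. For admissible $p$, reduction modulo $p$ is a surjective homomorphism $\Gamma\to G$.

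The coefficients $e^k,\ldots,e^{2k-1}$ of $e_k,\ldots,e_{2k-1}$ are homomorphisms $\Gamma\to\ZZ$, and hence classes in $H^1(B,\ZZ)$. Evaluating their $n$-fold cup products defines a homomorphism
$$
\Xi:H_n(B,\ZZ)\longrightarrow\Lambda^n\ZZ^k .
$$
We claim that the image of $\Xi$ has rank at least $b$. By Nomizu's theorem \cite{nomizu}, the ring $H^*(B,\RR)$ is computed by left-invariant forms. Dually, $H_n(B,\RR)$ is the Lie algebra homology of $\LL(\RR)$, and $\Xi\otimes\RR$ is induced by the projection $\LL(\RR)\to\RR^k$. Let $E$ be the span of $e_k,\ldots,e_{2k-1}$, and let $F$ be the span of $e_{2k},\ldots,e_{4k-1}$. Since $[E,E]\subset F$, the Lie algebra boundary operator restricts to a map
$$
\partial:\Lambda^nE\longrightarrow F\otimes\Lambda^{n-2}E .
$$
Its kernel has dimension at least $b$, consists of cycles, and injects into $\Lambda^n\RR^k$. This proves the claim.

Because the stable homotopy groups of spheres are finite in positive degrees \cite{serre}, the classes represented by stably framed manifolds form a subgroup of finite index in $H_n(B,\ZZ)$. The image of this subgroup under $\Xi$ still has rank $\geq b$. For all large $p$, its reduction modulo $p$ is therefore a subspace of $\Lambda^nV$ with at least $p^b$ elements. On the other hand, at most $p^{nka}$ elements of $\Lambda^nV$ have length $\leq a$. Hence some element of our subspace has length at least $b/nk$.

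We have now found a (possibly disconnected) stably framed manifold, with a map to $B$ and hence to $BG$, whose invariant $\xi$ has the required length. Since $n\geq4$ and $G$ is finitely presented, framed surgeries on $0$- and $1$-spheres \cite[Theorem 1.2]{wallbook} make this manifold connected, and make the map to $BG$ an isomorphism on $\pi_1$. These surgeries do not change the class in $H_n(BG,\ZZ)$, and so do not change $\xi$.
\end{proof}

Theorem \ref{finite} now follows. If $f:X\to M$ has degree $d$ prime to $p$, then $\xi(X,\rho\circ f_*)=d\,\xi(M,\rho)$. Propositions \ref{key} and \ref{exist} therefore give
$$
\Vol_r(X)\geq\frac{b}{Cnk}\geq c_nk^{n-1}
$$
for large $k$. Since $M$ is stably parallelizable, its Pontryagin and Stiefel-Whitney numbers vanish, and in particular $\chi(M)$ is even. If $n$ is odd, $\chi(M)=0$. If $n\geq6$ is even, we can arrange this by taking connected sums with copies of $S^2\times S^{n-2}$ or $S^3\times S^{n-3}$, which affects none of the other conclusions.

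To prove Theorem \ref{einstein}, we use the fact that connected sums can lower the Euler characteristic without lowering our volume bound.

\begin{prop}
\label{four}
Let $M^4$ be as in Theorem \ref{finite}, and let $\chi\equiv\tau\bmod 2$. Then there is a $4$-manifold $X$, with Euler characteristic $\chi$ and signature $\tau$, which maps to $M$ with degree one and satisfies conditions {\rm (b)} and {\rm (c)} of Theorem \ref{einstein}. Its fundamental group is the free product of $\pi_1(M)$ with a free group.
\end{prop}

\begin{proof}
The universal cover $\tilde M$ is compact, simply connected, and stably parallelizable, so its intersection form is even and has signature zero. By Wall's theorem \cite{wall}, simply connected $4$-manifolds with isomorphic intersection forms become diffeomorphic after connected sum with enough copies of $S^2\times S^2$. Thus $\tilde M\#i(S^2\times S^2)$ is a connected sum of copies of $S^2\times S^2$ for all large $i$. Now set
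$$
X_0=M\,\#\,i(S^2\times S^2)\,\#\,|\tau|Q,\qquad X=X_0\,\#\,j(S^1\times S^3),
$$
where $Q$ is $\CP_2$ or $\overline{\CP}_2$, according to the sign of $\tau$. Then $X$ has signature $\tau$, and $\chi(X)=\chi(M)+2i+|\tau|-2j$. Since $\chi(M)$ is even, for each large $i$ there is a $j\geq1$ that makes this equal to $\chi$. The cover of $X$ associated with $\pi_1(X)\to\pi_1(M)$ then satisfies (b).

The volume entropy $h(g)$ is the exponential growth rate of the volume of balls in the universal cover, and the minimal volume entropy is $\inf_g h(g)\Vol(X,g)^{1/4}$. Choose metrics on $X$ of uniformly bounded volume in which each of the $j$ handles contains a round cylinder of length $L$ and radius $1/L$. Since $\pi_1(X_0)$ is finite, the universal cover is a tree of congruent compact pieces, each of which meets $\nu=2j|\pi_1(M)|$ cylinders. A ball of radius $t$ meets at most $\nu^{2+t/L}$ pieces, so $h\leq(\log\nu)/L$. Letting $L\to\infty$ shows that the minimal volume entropy vanishes. The simplicial volume is at most a constant times $h^4\Vol$ by \cite{gromov}, and so vanishes too.
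\end{proof}

Given $\chi$ and $\tau$, choose $k$ so large that $c_4k^3>\frac{4\pi^2}{3}\chi$, and let $X$ be as in Proposition \ref{four}. Any manifold homotopy equivalent to $X$ has Euler characteristic $\chi$, and maps to $M$ with degree $\pm1$. By Theorem \ref{finite}, it violates \eqref{euler}, and so admits no Einstein metric. Different primes $p$ give different fundamental groups, and this completes the proof of Theorem \ref{einstein}.

\section{Problems and Perspectives}
\label{problems}

The usual way to collapse a manifold is by means of an $\mathcal F$-structure, which is a compatible system of local torus actions in the sense of Cheeger and Gromov \cite{cg}. Paternain and Petean \cite{pp} proved that any $\mathcal F$-structure, even one with fixed points, allows the volume to tend to zero with sectional curvature bounded below. They also proved that every simply connected $5$-manifold carries such a structure. Theorem \ref{finite} therefore immediately implies the following:

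\begin{prop}
In every dimension $n\geq5$, there are manifolds with finite fundamental group and vanishing characteristic numbers which admit no $\mathcal F$-structure. In dimension five, there are such manifolds $M$ with $\Vol_r(M)$ arbitrarily large, but with $\Vol_r(\tilde M)=0$.
\end{prop}

The minimal volume can be just as sensitive to finite covers:

\begin{prop}
There are $4$-manifolds of arbitrarily large minimal volume which are finitely covered by manifolds of minimal volume zero.
\end{prop}

\begin{proof}
Apply Proposition \ref{four} with $\chi=\tau=0$. The resulting $X$ is finitely covered by $a(S^2\times S^2)\#(a+1)(S^1\times S^3)$ for some $a\geq1$. This cover is known \cite{kot} to have minimal volume zero. Indeed, the diagonal circle action on $S^2\times S^2$ is free away from four fixed points, two of each sign. Take $a$ copies, delete invariant balls around the fixed points, and glue the boundary spheres equivariantly in pairs of opposite sign, so that the result is connected. This produces a free circle action on the manifold in question, and shrinking its orbits collapses the volume with bounded curvature \cite{cg}.
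\end{proof}

However, our obstruction does not require any torsion in the fundamental group.

\begin{prop}
In every dimension $n\geq4$, there are manifolds with torsion-free nilpotent fundamental group and arbitrarily large $\Vol_r$.
\end{prop}

\begin{proof}
In the proof of Proposition \ref{exist}, perform the surgeries over $B$ rather than over $BG$. The resulting manifold has fundamental group $\Gamma$, and Proposition \ref{key} applies to the reduction $\Gamma\to G$.
\end{proof}

The manifolds of Theorem \ref{einstein} have infinite fundamental group only because we used copies of $S^1\times S^3$ to reduce $\chi$. One might hope to dispense with them:

\begin{conj}
\label{hope}
There are smooth $4$-manifolds with finite fundamental group and signature zero which are not homotopy equivalent to any Einstein manifold.
\end{conj}

The exponent in Theorem \ref{finite} gives some reason to believe this. A group of order $p^d$ has a presentation with $d$ generators and $d(d+1)/2$ relations, so $G_{4,k,p}$ is the fundamental group of a smooth $4$-manifold with $\tau=0$ and $\chi=O(k^2)$. By contrast, any Einstein manifold which realizes the $4$-vector $\xi$ of Proposition \ref{exist} must have $\chi\geq\frac{3c_4}{4\pi^2}k^3$. To prove Conjecture \ref{hope}, it would thus suffice to realize this $\xi$ by a smooth manifold with finite fundamental group, $\tau=0$, and $\chi=o(k^3)$. We have not been able to do so.

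Finally, the volume bound by itself places no restriction on Bach-flat metrics. By a theorem of Taubes \cite{taubes}, $M\#j\overline{\CP}_2$ is anti-self-dual for some metric once $j$ is large, and this manifold still maps to $M$ with degree one. There are therefore Bach-flat $4$-manifolds with finite fundamental group and arbitrarily large $\Vol_r$. Whether the manifolds of Theorem \ref{einstein} with $\tau=0$ admit Bach-flat metrics remains an open question.

\begin{thebibliography}{99}

\bibitem{bcg} G.~Besson, G.~Courtois, and S.~Gallot, {\em Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem{bog} F.~A. Bogomolov, {\em The Brauer group of quotient spaces by linear group actions}, Math. USSR-Izv. 30 (1988), 455--485.

\bibitem{cg} J.~Cheeger and M.~Gromov, {\em Collapsing Riemannian manifolds while keeping their curvature bounded. I}, J. Differential Geom. 23 (1986), 309--346.

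\bibitem{courtois} G.~Courtois, {\em Lemme de Margulis \`a courbure de Ricci minor\'ee (d'apr\`es Vitali Kapovitch et Burkhard Wilking)}, S\'eminaire Bourbaki, Ast\'erisque 367--368 (2015).

\bibitem{ff} H.~Federer and W.~H. Fleming, {\em Normal and integral currents}, Ann. of Math. 72 (1960), 458--520.

\bibitem{fuks} D.~B. Fuks, {\em Cohomology of Infinite-Dimensional Lie Algebras}, Consultants Bureau, New York, 1986.

\bibitem{gromov} M.~Gromov, {\em Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982), 5--99.

\bibitem{hit} N.~Hitchin, {\em Compact four-dimensional Einstein manifolds}, J. Differential Geom. 9 (1974), 435--441.

\bibitem{kw} V.~Kapovitch and B.~Wilking, {\em Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

\bibitem{kot} D.~Kotschick, {\em Entropies, volumes, and Einstein metrics}, in Global Differential Geometry, Springer Proc. Math. 17, 2012, 39--54.

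\bibitem{lebric} C.~LeBrun, {\em Ricci curvature, minimal volumes, and Seiberg-Witten theory}, Invent. Math. 145 (2001), 279--316.

\bibitem{lebbach} C.~LeBrun, {\em Bach-flat K\"ahler surfaces}, J. Geom. Anal. 30 (2020), 2491--2514.

\bibitem{overview} C.~LeBrun, {\em An overview of Einstein $4$-manifolds}, arXiv:2609.03033.

\bibitem{nomizu} K.~Nomizu, {\em On the cohomology of compact homogeneous spaces of nilpotent Lie groups}, Ann. of Math. 59 (1954), 531--538.

\bibitem{ozuch} T.~Ozuch, {\em Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

\bibitem{pp} G.~P. Paternain and J.~Petean, {\em Minimal entropy and collapsing with curvature bounded from below}, Invent. Math. 151 (2003), 415--450.

\bibitem{petean} J.~Petean, {\em The Yamabe invariant of simply connected manifolds}, J. Reine Angew. Math. 523 (2000), 225--231.

\bibitem{peyre} E.~Peyre, {\em Unramified cohomology and rationality problems}, Math. Ann. 296 (1993), 247--268.

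\bibitem{samb} A.~Sambusetti, {\em An obstruction to the existence of Einstein metrics on $4$-manifolds}, Math. Ann. 311 (1998), 533--547.

\bibitem{sauer} R.~Sauer, {\em Volume and homology growth of aspherical manifolds}, Geom. Topol. 20 (2016), 1035--1059.

\bibitem{serre} J.-P. Serre, {\em Groupes d'homotopie et classes de groupes ab\'eliens}, Ann. of Math. 58 (1953), 258--294.

\bibitem{taubes} C.~H. Taubes, {\em The existence of anti-self-dual conformal structures}, J. Differential Geom. 36 (1992), 163--253.

\bibitem{wall} C.~T.~C. Wall, {\em On simply-connected $4$-manifolds}, J. London Math. Soc. 39 (1964), 141--149.

\bibitem{wallbook} C.~T.~C. Wall, {\em Surgery on Compact Manifolds}, 2nd ed., Amer. Math. Soc., Providence, RI, 1999.

\end{thebibliography}

\end{document}
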